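\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}
\title[Support theorems for singular Volterra equations]{Stochastic Volterra equations with singular kernels: Support theorems and pre-Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the support of the law of a multidimensional stochastic Volterra equation whose kernel is unbounded at the origin. The noise is multiplicative and may be degenerate. The result covers fractional kernels with any Hurst index $H\in(0,\frac12)$. It also covers super rough kernels, under a finiteness condition that holds for analytic coefficients. In addition to the usual controls along the diffusion vector fields, the support contains free controls along their derivatives in one another's directions. As a result, the Stroock--Varadhan description fails in general, whatever correction is added to the drift. We apply the theorem to rough volatility models with perfect correlation.
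\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}
This paper solves the Stroock--Varadhan support problem for stochastic Volterra equations with singular, regularly varying kernels and smooth diffusion coefficients. That is, we identify the paths which the solution follows, to any prescribed accuracy, with positive probability. We also give a rank condition under which every continuous path has this property.

Let $W=(W^1,\dots,W^m)$ be a standard Brownian motion. The equation of interest is
\begin{equation}
X_t=x_0+\int_0^tK(t-s)\Big[b(X_s)\,ds+\sum_{i=1}^m\sigma_i(X_s)\,dW^i_s\Big],\quad 0\le t\le 1.
\label{E:sve}
\end{equation}
Here $x_0\in\R^d$, the drift $b$ is a locally Lipschitz vector field on $\R^d$, and $\sigma_1,\dots,\sigma_m$ are $C^\infty$ vector fields. The scalar kernel $K$ tends to infinity at the origin (see Assumption A below). The basic example is $K(t)=t^{H-1/2}$ with $0<H<\frac12$, the kernel used in rough volatility modeling \cite{BFG}. For vector fields $v$ and $w$, we write $\nabla_vw=(Dw)v$ for the derivative of $w$ in the direction of $v$.

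If $K\equiv1$, then $X$ is a diffusion. Stroock and Varadhan \cite{SV} showed that its support is the closure of the set of solutions to
$$
\dot\varphi=b(\varphi)-\frac12\sum_i\nabla_{\sigma_i}\sigma_i(\varphi)+\sum_iu^i\sigma_i(\varphi),
$$
where the controls $u^i$ are arbitrary. Their theorem was extended to path-dependent equations by Cont and Kalinin \cite{CK}, and to Volterra equations by Kalinin \cite{Ka}. The kernels in \cite{Ka} are regular, so that the solution is a semimartingale. For singular kernels, the support is known when the noise is additive, since it can then be read off from that of a Gaussian process (see \cite{Ch}, and \cite{Ga,BJ} for applications). To the best of our knowledge, no description was available for a singular kernel and general multiplicative noise. The obstacle is that the Stratonovich correction is proportional to $K(0+)$, and so it is infinite. Wong--Zakai approximations have to be renormalized, and the number of terms in the pathwise theory grows without bound as $H\to0$ (see \cite{BFGMS}).

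Our main result, Theorem \ref{T:main}, states that the support of $X$ is the closure of the set of solutions to
\begin{equation}
\varphi_t=x_0+\int_0^tK(t-s)\Big[b+\sum_iu^i_s\sigma_i+\sum_{i,j}u^{ij}_s\nabla_{\sigma_i}\sigma_j\Big](\varphi_s)\,ds,
\label{E:skel}
\end{equation}
where $u^i$ and $u^{ij}$ are arbitrary bounded functions. Moreover, the closure does not change if controls are allowed along all the fields generated from $\sigma_1,\dots,\sigma_m$ by the operation $\nabla$. These fields form a pre-Lie algebra, which takes over the role played for diffusions by the Lie algebra. One consequence is that a single Brownian motion can produce full support on the path space in any dimension.

The closest earlier results concern stochastic partial differential equations. Divergent corrections already had to be handled in the support theorem of Bally, Millet, and Sanz-Sol\'e \cite{BMS}. Chouk and Friz \cite{CF} discovered, for the generalized parabolic Anderson model, that a divergent counterterm turns into a free parameter in the support. Hairer and Sch\"onbauer \cite{HS} proved a general theorem of this kind for subcritical singular parabolic equations, with the free parameters given by a subgroup of the renormalization group. The controls $u^{ij}$ in (\ref{E:skel}) are an instance of the same phenomenon. The proofs in \cite{CF,HS} lift the noise to a finite family of iterated integrals. Our proof uses no lift and gives the same explicit answer for all $H$. It also applies to super rough kernels, for which the solution need not be H\"older continuous of any order.

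We take our starting point from Gulisashvili's work \cite{Gu} on large deviations in super rough Gaussian volatility models. In \cite{Gu}, an It\^o integral is compared with a discretization of it. The comparison is stopped when the increments of the Volterra process first violate a prescribed bound, and the stopped error is estimated by an exponential martingale inequality. The argument needs only Fernique's condition on the kernel. We use this scheme with one essential change: the increments are measured in anisotropic norms that depend on the position and on the time scale. In this form, it replaces a renormalized Wong--Zakai theorem (see Lemma \ref{L:switch}).

The paper is organized as follows. Section \ref{S:ker} introduces the class of kernels and collects basic estimates. Section \ref{S:alg} defines the pre-Lie algebra and the controlled equations. In Section \ref{S:main}, we state Theorem \ref{T:main}, outline its proof, and derive a criterion for full support. Section \ref{S:app} contains applications. The proof of Theorem \ref{T:main} occupies Section \ref{S:proof}.

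\section{Stochastic Volterra Equations with Singular Kernels}\label{S:ker}
We put $K(t)=0$ for $t\le0$ and write $(K*f)(t)=\int_0^tK(t-s)f_s\,ds$. The supremum norm on $C([0,1];\R^d)$ is denoted by $\|\cdot\|$, and $\sigma\,dW$ stands for $\sum_i\sigma_i\,dW^i$. For $0<\delta\le1$, set
$$
\kappa(\delta)=\int_0^\delta|K(t)|\,dt,\qquad \eta(\delta)=\Big\{\int_0^\delta K(t)^2dt\Big\}^{\frac12},
$$
$$
\lambda(\delta)=\sqrt{1+\log(1/\delta)},\qquad \psi(\delta)=\int_0^\delta\lambda(t)\,d\eta(t).
$$

\noindent\underline{Assumption A:} The kernel $K$ belongs to $C^1(0,1]$, and for some $H\in[0,\frac12]$,
$$
\lim_{t\downarrow0}K(t)=+\infty,\qquad\lim_{t\downarrow0}\frac{tK'(t)}{K(t)}=H-\frac12.
$$
If $H=0$, we also require that $K\in L^2[0,1]$, that $\psi(1)<\infty$ (Fernique's condition), and that $\eta(t)^2=o(\sqrt t\,K(t))$ as $t\downarrow0$.
\medskip

Assumption A is in force from now on.

\begin{remark}\label{R:ex}
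The assumption holds for $K(t)=t^{H-1/2}e^{-ct}$ with $0<H<\frac12$, and for such kernels multiplied by a power of $\log(e/t)$. It holds for $K(t)=\log(e/t)$, where $H=\frac12$. It also holds, with $H=0$, for
$$
K(t)=t^{-\frac12}\big(\log(e/t)\big)^{-\frac{\beta+1}{2}},\quad\beta>1,
$$
since then $\eta(t)^2=\beta^{-1}(\log(e/t))^{-\beta}$. Up to scaling, this is the kernel of the logarithmic Brownian motion of Mocioalca and Viens \cite{MV}, the main super rough example in \cite{Gu}.
\end{remark}

Define $\omega_0(\delta)=\delta^{\frac12+\frac{2H}{3}}$ if $H>0$, and $\omega_0(\delta)=\kappa(\delta)$ if $H=0$.

\begin{lemma}\label{L:ker}
(i) The functions $\kappa$ and $\eta$ are regularly varying at zero with indices $H+\frac12$ and $H$. Moreover, $\kappa(t)\le\sqrt t\,\eta(t)$ and $|K'(t)|\le C\kappa(t)t^{-2}$ on $(0,1]$.

(ii) For $0\le t\le1$ and $0<h\le1$,
\begin{align*}
\|K(t-\cdot)-K(t-h-\cdot)\|_{L^2[0,1]}&\le C\eta(h),\\
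\|K(t-\cdot)-K(t-h-\cdot)\|_{L^1[0,1]}&\le C\omega_0(h).
\end{align*}

(iii) We have $\eta\lambda\le\psi$. As $\delta\downarrow0$,
$$
\frac{\delta}{\kappa(\delta)}\to0,\qquad\frac{\sqrt\delta\,\eta(\delta)^2}{\kappa(\delta)}\to0,\qquad\frac{\psi(\delta)}{\delta^{H/3}}\to0,\qquad\frac{\omega_0(\delta)\lambda(\delta)}{\delta^{\frac12+\frac H3}}\to0.
$$
\end{lemma}

\begin{proof}
The kernel is regularly varying with index $H-\frac12$. By Karamata's theorem (see \cite{BGT}, Section 1.5), $\kappa(t)\sim tK(t)/(H+\frac12)$. By the same theorem, $\eta(t)^2\sim tK(t)^2/(2H)$ if $H>0$, and $\eta$ is slowly varying if $H=0$. Together with the Cauchy--Schwarz inequality, this gives (i).

To prove (ii), treat separately the arguments of $K$ that are smaller than $2h$. The square of the first norm is then at most $C\eta(h)^2+h^2\int_h^1(K')^2$, and the second norm is at most $C\kappa(h)+h\int_h^1|K'|$. Now apply (i) and Karamata's theorem. For the second norm with $H>0$, use $\kappa\le C\omega_0$ and $\frac12+\frac{2H}3<1$.

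The inequality in (iii) holds because $\lambda$ decreases, and the first limit follows from $K(0+)=\infty$. For $H>0$, the other limits follow by comparing indices. For $H=0$, they follow from Assumption A and the bound $\kappa(\delta)\lambda(\delta)\le\sqrt\delta\,\psi(\delta)$.
\end{proof}

Let $\|\xi\|_*=\inf\{c>0:\E\exp(|\xi|^2/c^2)\le2\}$ be the sub-Gaussian norm of a random vector in $\R^d$. We will use two standard facts.

\smallskip
(G1) If $\ell\in L^2[0,1]$ is deterministic and $U$ is a progressively measurable matrix process with $|U|\le c$, then $\|\int_0^1\ell_sU_s\,dW_s\|_*\le Cc\|\ell\|_{L^2}$. A sum of martingale differences bounded by constants $c_k$ has norm at most $C(\sum c_k^2)^{1/2}$. These are the exponential martingale inequality and the Azuma--Hoeffding inequality.

\smallskip
(G2) Let $V$ be a process on an interval of length $\delta\le1$, and let $y\ge1$. If $\|V_t-V_{t'}\|_*\le c\,\eta(|t-t'|)$, then $V$ has a continuous version. Its oscillation is at most $Ccy\psi(\delta)$ outside an event of probability at most $2\exp\{-y^2\lambda(\delta)^2\}$. If instead $\|V_t-V_{t'}\|_*\le c|t-t'|/\delta$, the same holds with the bound $Ccy\lambda(\delta)$. This is the tail form of Dudley's inequality (see \cite{Ve}, Theorem 8.1.6). In particular, a family of processes on $[0,1]$ with tight initial values that satisfies the first bound uniformly is tight.

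\smallskip
For bounded Lipschitz coefficients, Picard iteration gives a unique strong solution to (\ref{E:sve}). It is continuous by Lemma \ref{L:ker}(ii), (G1), and (G2). For general coefficients, truncation defines the solution up to an explosion time.

\begin{definition}\label{D:supp}
The support $\cS$ is the set of all $\varphi\in C([0,1];\R^d)$ such that, for every $\varepsilon>0$, with positive probability $X$ exists on $[0,1]$ and $\|X-\varphi\|<\varepsilon$.
\end{definition}

If $X$ does not explode, then $\cS$ is the topological support of its law.

\section{Pre-Lie Algebras and Controlled Volterra Equations}\label{S:alg}
\begin{definition}\label{D:mon}
The monomials of degree one are $\sigma_1,\dots,\sigma_m$. The monomials of degree $n\ge2$ are the expressions $\nabla_vw$, where $v$ and $w$ are monomials with $\deg v+\deg w=n$. The real linear span of the monomials of degree at most $n$ is denoted by $\g_n$. We set $\g=\bigcup_n\g_n$ and $\g(x)=\{v(x):v\in\g\}$.
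\end{definition}

Each $\g_n$ is finite-dimensional. The symmetry of second derivatives gives the identity
\begin{equation}
\nabla_v(\nabla_{w'}w'')=\nabla_{w'}(\nabla_vw'')+\nabla_{\nabla_vw'}w''-\nabla_{\nabla_{w'}v}w''.
\label{E:prelie}
\end{equation}
It says that $\g$ is a pre-Lie algebra (see, e.g., \cite{CL}). Since $[v,w]=\nabla_vw-\nabla_wv$, the space $\g$ contains the Lie algebra generated by $\sigma_1,\dots,\sigma_m$.

\begin{definition}\label{D:C}
We denote by $\cC_n$ the closure in $C([0,1];\R^d)$ of the set of continuous paths that satisfy
$$
\varphi_t=x_0+\int_0^tK(t-s)(b+u_s)(\varphi_s)\,ds,\quad0\le t\le1,
$$
for some bounded measurable function $u:[0,1]\to\g_n$.
\end{definition}

Thus $\cC_2$ is the closure of the set of solutions to (\ref{E:skel}). The next condition is needed only when $H=0$.

\medskip
\noindent\underline{Assumption F:} For every $R>0$, there exist $N$ and $C$ with the following property. If $|x|\le R$ and $v,w$ are monomials of degree at most $N$, then $\nabla_vw(x)$ is a linear combination of the values at $x$ of the monomials of degree at most $N$, with coefficients bounded by $C$.

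\begin{remark}\label{R:F}
By compactness, Assumption F holds if $\g(x)=\R^d$ for all $x$. It also holds whenever $\sigma_1,\dots,\sigma_m$ are real analytic. Indeed, by Frisch's theorem \cite{Fr}, the ring of functions analytic near a closed ball is Noetherian. Hence the module generated by the monomials over this ring is generated by finitely many of them.
\end{remark}

\section{Support Theorems}\label{S:main}
We can now state the main result.

\begin{theorem}\label{T:main}
Let $b$ be locally Lipschitz, let $\sigma_1,\dots,\sigma_m$ be smooth, and let Assumption A hold. If $H=0$, let Assumption F hold as well. Then
$$
\cS=\cC_2=\cC_n\quad\mbox{for all }n\ge2.
$$
\end{theorem}

The proof is given in Section \ref{S:proof}. It has two parts.

In the first part, we show that adding an adapted $\g_n$-valued control to the drift of (\ref{E:sve}) does not take the solution out of $\cS$. For $n=1$, this is Girsanov's theorem. New directions are created by rapidly oscillating controls with random signs. When the sign is that of a recent Brownian increment, we obtain the fields $\nabla_{\sigma_i}\sigma_j$ (Lemma \ref{L:noise}). When the signs are independent of the noise, we obtain $\nabla_vw$, provided that $\nabla_vv$ or $\nabla_ww$ is already available (Lemma \ref{L:signs}). Identity (\ref{E:prelie}) then yields all of $\g$. The condition $K(0+)=\infty$ is what makes the fluctuations of these controls negligible.

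In the second part, we show that a $\g$-valued control can imitate the noise or cancel it (Lemma \ref{L:switch}). On each cell of a grid of mesh $\Delta$, the control reproduces the increment of $\int\sigma\,dW$ over the preceding cell. The required forcing is of size $\Delta^{-1/2}$ and is built from the values of $\sigma$ at past positions. A control, however, acts only in the directions $\g(x)$ at the current position $x$. We must therefore show that the part of the forcing that cannot be reproduced tends to zero. This is where the stopping argument of \cite{Gu} and the anisotropic norms enter.

\begin{remark}\label{R:credit}
Several other ingredients have classical ancestors. Delayed interpolation was combined with Girsanov's theorem by Millet and Sanz-Sol\'e \cite{MS}. Enlarging a set of control directions step by step is the saturation method of Jurdjevic and Kupka \cite{JK}. The norms in Subsection \ref{SS:norm} are modeled on the balls of Nagel, Stein, and Wainger \cite{NSW}, with $\nabla$ in place of the Lie bracket. The proof of Lemma \ref{L:norm}(iii) is the self-concordance argument of Nesterov and Nemirovskii \cite{NN}.
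\end{remark}

\begin{remark}\label{R:holder}
If $0<\beta<H$, then Theorem \ref{T:main} also holds in the $\beta$-H\"older topology. All the approximations in the proof go through Lemma \ref{L:stab}, and by Kolmogorov's criterion, the processes in that lemma are tight in this topology. We do not know whether Assumption F can be dropped when $H=0$.
\end{remark}

\begin{theorem}\label{T:full}
Let $b$ be locally Lipschitz, let $\sigma_1,\dots,\sigma_m$ be smooth, and let Assumption A hold. If $\g(x)=\R^d$ for all $x$, then $\cS$ consists of all continuous paths starting at $x_0$.
\end{theorem}

\begin{proof}[Derivation of Theorem \ref{T:full} from Theorem \ref{T:main}]
Assumption F holds by Remark \ref{R:F}. Let $\varphi=x_0+K*f$ with $f$ continuous. For some $n$, the monomials of degree at most $n$ span $\R^d$ at every point of the compact range of $\varphi$. Hence the equation $u_t(\varphi_t)=f_t-b(\varphi_t)$ has a continuous $\g_n$-valued solution $u$, and $\varphi\in\cC_n=\cS$.

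It remains to see that the functions $K*f$ are dense among the continuous functions vanishing at zero. If a finite signed measure $\nu$ on $(0,1]$ annihilates them, then $\int K(t-s)\,\nu(dt)=0$ for almost all $s\in[0,1]$. Since $K>0$ near zero, Titchmarsh's convolution theorem gives $\nu=0$ (compare \cite{Ch}).
\end{proof}

\begin{remark}
Take $m=1$ and $\sigma(x)=(1,x_1,x_1^2,\dots,x_1^{d-1})$. The fields $(\nabla_\sigma)^k\sigma=\partial_1^k\sigma$, $0\le k<d$, span $\R^d$ everywhere, so Theorem \ref{T:full} applies. The Lie algebra generated by $\sigma$ is one-dimensional.
\end{remark}

\section{Applications}\label{S:app}
In this section, $K$ is also assumed to be nonnegative and nonincreasing. It then has a resolvent of the first kind, that is, a finite measure $\mathcal L$ on $[0,1]$ with $\mathcal L*K=1$ (see \cite{GLS}, Theorem 5.5.5). For a fractional kernel, $\mathcal L(dt)$ is a positive multiple of $t^{-H-1/2}dt$.

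We first show that the second order controls in (\ref{E:skel}) cannot be replaced by a change of drift.

\begin{theorem}\label{T:fail}
Let $K(t)=t^{H-1/2}$ with $0<H<\frac12$. Let $d=2$, $m=1$, $x_0=0$, $b=0$, and $\sigma(y,z)=(1,y)$. Then there is no locally bounded measurable vector field $\tilde b$ for which $\cS$ is the closure of the set of solutions to
$$
\varphi=K*\big(\tilde b(\varphi)+u\,\sigma(\varphi)\big),\quad u\in L^2[0,1].
$$
\end{theorem}

\begin{proof}
Since $\nabla_\sigma\sigma=(0,1)$, Theorem \ref{T:full} shows that $\cS$ contains every continuous path starting at zero. Let $\varphi=(y,z)$ solve the displayed equation, with $\|\varphi\|\le2$. Put $f=\tilde b_1(\varphi)+u$. Then $y=K*f$ and $z=K*(yf+g)$, where $g=\tilde b_2(\varphi)-y\tilde b_1(\varphi)$ is bounded by a constant $C$ independent of $u$.

The function $|t|^{H-1/2}$ has a positive Fourier transform, so $\int_0^tf\,(K*f)\,ds\ge0$. Therefore
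$$
(\mathcal L*z)(t)=\int_0^t(y_sf_s+g_s)\,ds\ge-Ct,\quad0\le t\le1.
$$
This inequality survives uniform limits. The path $y=0$, $z_t=-t^H$ has norm one, and for it $(\mathcal L*z)(t)=-c\sqrt t$ with $c>0$. So this path lies in $\cS$ but not in the closure.
\end{proof}

\begin{remark}
By Theorem \ref{T:main}, the support does not change when $\sigma$ is replaced by $\sqrt\varepsilon\sigma$. The rate function in the small-noise large deviation principle is finite only on solutions of the equation in Theorem \ref{T:fail} with $\tilde b=b$ (see \cite{JP}). In the example above, it is therefore identically infinite on an open set that has positive probability for every $\varepsilon>0$.
\end{remark}

Next, consider a Gaussian stochastic volatility model in which one Brownian motion $B$ drives both the price and the volatility. The volatility process and the log-price are
\begin{align*}
\widehat B_t&=\int_0^tK(t-s)\,dB_s,\\
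\log\frac{S_t}{S_0}&=\rho\int_0^ta(s)\theta(\widehat B_s)\,dB_s-\frac12\int_0^ta(s)^2\theta(\widehat B_s)^2ds,
\end{align*}
where $\rho=\pm1$. We assume that $a$ is positive, continuous, and of bounded variation, and that $\theta$ is real analytic and not constant. The rough Bergomi model \cite{BFG} corresponds to a fractional kernel and an exponential function $\theta$.

\begin{theorem}\label{T:vol}
The support of the pair $(\widehat B,\log(S/S_0))$ consists of all continuous $\R^2$-valued paths starting at zero.
\end{theorem}

\begin{proof}
Put $M_t=\int_0^t\theta(\widehat B_s)\,dB_s$ and $\widehat M_t=\int_0^tK(t-s)\,dM_s$. The pair $(\widehat B,\widehat M)$ solves (\ref{E:sve}) with $b=0$ and $\sigma(y,z)=(1,\theta(y))$. For $k\ge1$, we have $(\nabla_\sigma)^k\sigma=(0,\theta^{(k)}(y))$, and at each point one of these vectors is not zero. By Theorem \ref{T:full}, $(\widehat B,\widehat M)$ has full support.

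The stochastic Fubini theorem gives $M=\mathcal L*\widehat M$. Convolution with $\mathcal L$ is continuous on the space of continuous functions vanishing at zero. Its range is dense, because it maps $K*f$ to $\int_0^\cdot f$. Thus $(\widehat B,M)$ has full support.

Finally, $M\mapsto\int_0^\cdot a\,dM=aM-\int_0^\cdot M\,da$ is a homeomorphism of the same space, whose inverse is obtained by replacing $a$ with $1/a$. Hence $(\widehat B,\log(S/S_0))$ is the image of $(\widehat B,M)$ under a homeomorphism.
\end{proof}

So in these rough and super rough models, even perfect correlation excludes no joint scenario for the price and the volatility process. This is false for bounded kernels. If $K\equiv1$, $a\equiv1$, $\theta(y)=y$, and $\rho=-1$, then It\^o's formula gives $\log(S_t/S_0)\le t/2$.

\section{Proof of Theorem \ref{T:main}}\label{S:proof}
\subsection{Localization and Stability}\label{SS:loc}
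Fix $R>|x_0|+2$, and let $B_R$ be the closed ball of radius $R$ centered at zero. Whether a path of norm less than $R-2$ belongs to $\cS$, or to $\cC_n$, depends only on the coefficients in $B_R$. We multiply $b$ and $\sigma_i$ by a smooth compactly supported function equal to one near $B_R$. From now on, $b$ is bounded and Lipschitz, and each monomial is bounded together with its derivatives. If $H=0$, the property in Assumption F still holds on $B_R$. Since $R$ is arbitrary, it suffices to prove that $\cS$, $\cC_2$, and $\cC_n$ contain the same paths of norm less than $R-2$.

By a \emph{control} we mean a bounded progressively measurable process with values in a finite-dimensional subspace of $\g$. It may be defined on any filtered probability space that satisfies the usual conditions and carries an $(\cF_t)$-Brownian motion $W$. For a control $u$ and $\iota\in\{0,1\}$, let $X^{\iota,u}$ be the solution to
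\begin{equation}
Z_t=x_0+\int_0^tK(t-s)\big[(b+u_s)(Z_s)\,ds+\iota\,\sigma(Z_s)\,dW_s\big].
\label{E:ctrl}
\end{equation}
In particular, $X=X^{1,0}$.

\begin{lemma}\label{L:stab}
Let $Z^n$ be continuous adapted processes that satisfy (\ref{E:ctrl}) with an extra term $E^n_t$ on the right-hand side. Suppose that
$$
\|E^n_t-E^n_s\|_*\le C\eta(|t-s|)\quad\mbox{and}\quad\sup_t\E|E^n_t|^2\to0.
$$
Then $\|Z^n-X^{\iota,u}\|\to0$ in probability. The filtration may be enlarged in a way that depends on $n$, provided that $W$ remains a Brownian motion.
\end{lemma}

\begin{proof}
The bounded function $d_n(t)=\E|Z^n_t-X^{\iota,u}_t|^2$ satisfies
$$
d_n\le C_0\sup_t\E|E^n_t|^2+C_0\,K^2*d_n.
$$
Multiply by $e^{-ct}$, where $C_0\int_0^1K(t)^2e^{-ct}dt\le\frac12$, and take the supremum. This shows that $d_n\to0$ uniformly. By (G1) and (G2), the differences $Z^n-X^{\iota,u}$ are tight, and the lemma follows.
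\end{proof}

In particular, $X^{\iota,u^n}\to X^{\iota,u}$ in probability if the controls $u^n$ are uniformly bounded in a fixed $\g_k$ and tend to $u$ in $L^2(dt\otimes\PP)$.

\subsection{Rapidly Oscillating Random Controls}\label{SS:osc}
\begin{definition}\label{D:adm}
Let $\iota\in\{0,1\}$, and let $\Gamma\subset C([0,1];\R^d)$ be closed. A finite-dimensional space $\h\subset\g$ is called $(\iota,\Gamma)$-admissible if $X^{\iota,u}\in\Gamma$ almost surely for every $\h$-valued control $u$, on every probability space.
\end{definition}

We write $\Delta=2^{-n}$, $t_k=k\Delta$, and $J_k=[t_k,t_{k+1})$. A \emph{step process} is a bounded adapted real process that is constant on the cells $J_k$ for some $n$. Every bounded progressively measurable real process is an $L^2(dt\otimes\PP)$-limit of uniformly bounded step processes. To prove that $\h+\R v$ is admissible, it is therefore enough to consider the controls $u+cv$, where $u$ is $\h$-valued and $c$ is a step process.

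\begin{lemma}\label{L:avg}
Let $u$, $g$, and $u^n$ be controls. Put $Z=X^{\iota,u+u^n}$ and $f_t=u^n_t(Z_t)$. Let $\cG_k\subset\cF_{t_k}$ be increasing $\sigma$-algebras such that $f_t$ is $\cG_{k+1}$-measurable for $t\in J_k$, and set $\bar f_t=\E[f_t|\cG_k]$ on $J_k$. Suppose that, for some constants $a_n$,
\begin{equation}
|f_t|\le a_n,\qquad a_n\sqrt\Delta\to0,\qquad|\bar f_t|\le C.
\label{E:a}
\end{equation}
Then
\begin{equation}
\|Z_t-Z_s\|_*\le C\eta(|t-s|).
\label{E:mod}
\end{equation}
If, in addition,
\begin{equation}
\max_k\E\Big|\frac1\Delta\int_{J_k}\big(\bar f_t-g_t(Z_{t_k})\big)dt\Big|\to0,
\label{E:b}
\end{equation}
then $\|Z-X^{\iota,u+g}\|\to0$ in probability.
\end{lemma}

\begin{proof}
For $\ell\in L^2[0,1]$, the integrals $\int_{J_k}\ell\,(f-\bar f)\,dt$ are martingale differences bounded by $2a_n\sqrt\Delta\|\ell\|_{L^2(J_k)}$. By (G1) and Lemma \ref{L:ker}(ii), the increment of $K*(f-\bar f)$ between $s$ and $t$ has sub-Gaussian norm at most $Ca_n\sqrt\Delta\,\eta(|t-s|)$. All the other integrands in the equation for $Z$, including $\bar f$, are uniformly bounded. This proves (\ref{E:mod}).

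We now apply Lemma \ref{L:stab} with the control $u+g$ and
$$
E^n=K*(f-\bar f)+K*(\bar f-g(Z)).
$$
The bound on the increments holds, and the first term tends to zero. In the second term, replace $Z_s$ by $Z_{t_k}$ on $J_k$, and replace $K(t-\cdot)$ by its average over $J_k$. By (\ref{E:mod}) and Lemma \ref{L:ker}(ii), the error in $L^2(\PP)$ is at most $C\eta(\Delta)$. What remains is a combination of the averages in (\ref{E:b}), with coefficients whose absolute values sum to at most $\kappa(1)$. It is bounded and tends to zero in $L^1(\PP)$, hence in $L^2(\PP)$, uniformly in $t$.
\end{proof}

For small $\Delta$, we have $\iint_{0<s<t<\Delta}K(t-s)\,ds\,dt=\int_0^\Delta\kappa\sim\Delta\kappa(\Delta)/(H+\frac32)$. Regular variation of $\kappa$ then gives
\begin{align}
\frac1{\Delta\kappa(\Delta)}\iint_{0<s<t<\Delta/2}K(t-s)\,ds\,dt&\to\gamma_1:=\frac{2^{-H-\frac32}}{H+\frac32},\label{E:g1}\\
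\frac1{\Delta\kappa(\Delta)}\int_{\Delta/2}^\Delta\int_0^{\Delta/2}K(t-s)\,ds\,dt&\to\gamma_2:=\frac{1-2^{-H-\frac12}}{H+\frac32}>0.\label{E:g2}
\end{align}
In the next two proofs, $\kappa$ and $\eta$ stand for $\kappa(\Delta)$ and $\eta(\Delta)$.

\begin{lemma}\label{L:noise}
If $\h$ is $(1,\Gamma)$-admissible, $w\in\h$, and $1\le j\le m$, then $\h+\R\nabla_{\sigma_j}w$ is $(1,\Gamma)$-admissible.
\end{lemma}

\begin{proof}
Let $u$ be an $\h$-valued control and $c$ a step process. Put $A=\sqrt\Delta/\kappa$. Then $A\ge1/\eta\to\infty$, and $A\sqrt\Delta\to0$ by Lemma \ref{L:ker}(iii). Let $\zeta_k$ be the sign of $W^j_{t_k+\Delta/2}-W^j_{t_k}$. Set $u^n=0$ on the first half of $J_k$, and $u^n=Ac_{t_k}\zeta_kw$ on the second half. We verify the hypotheses of Lemma \ref{L:avg} with $\cG_k=\cF_{t_k}$.

For $t\in J_k$, let $m_t$ be the right-hand side of the equation for $Z_t$ with the integrals restricted to $[0,t_k]$. This variable is $\cG_k$-measurable. Since $A\kappa=\sqrt\Delta$,
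$$
Z_t-m_t=\int_{t_k}^tK(t-s)\sigma(Z_s)\,dW_s+O(\sqrt\Delta).
$$
Given $\cG_k$, the conditional $L^2$-norm of $Z_t-m_t$ is thus at most $C\eta$. Replacing $\sigma(Z_s)$ by $\sigma(m_s)$ in the integral costs at most $C\eta^2$ in the same norm. By Taylor's formula,
$$
w(Z_t)=w(m_t)+Dw(m_t)\int_{t_k}^tK(t-s)\sigma(m_s)\,dW_s+e_t,
$$
where $\E[|e_t|\,|\cG_k]\le C(\eta^2+\sqrt\Delta)$.

For deterministic $\ell$, Gaussian regression gives
$$
\E\Big[\zeta_k\int_{J_k}\ell\,dW^j\Big]=\frac2{\sqrt{\pi\Delta}}\int_{t_k}^{t_k+\Delta/2}\ell\,ds.
$$
The variable $\zeta_k$ is centered and independent of $\cG_k$ and of the other components of $W$. So for $t$ in the second half of $J_k$,
$$
\bar f_t=\frac{2c_{t_k}}{\sqrt\pi\,\kappa}\,Dw(m_t)\int_{t_k}^{t_k+\Delta/2}K(t-s)\sigma_j(m_s)\,ds+O\big(A\eta^2+A\sqrt\Delta\big).
$$
The first term is bounded, and the second tends to zero by Lemma \ref{L:ker}(iii). Hence (\ref{E:a}) and (\ref{E:mod}) hold. It follows that $\E|m_s-Z_{t_k}|\le C\eta$ on $J_k$. Using (\ref{E:g2}), we obtain (\ref{E:b}) with $g=2\pi^{-1/2}\gamma_2\,c\,\nabla_{\sigma_j}w$.

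The control $u+u^n$ is $\h$-valued, so $Z\in\Gamma$ almost surely. As $\Gamma$ is closed, $X^{1,u+g}\in\Gamma$ almost surely. Since $c$ was arbitrary, the lemma is proved.
\end{proof}

\begin{lemma}\label{L:signs}
Let $\h$ be $(\iota,\Gamma)$-admissible, and let $v,w\in\h$. If $\nabla_vv\in\h$ or $\nabla_ww\in\h$, then $\h+\R\nabla_vw$ is $(\iota,\Gamma)$-admissible.
\end{lemma}

\begin{proof}
Let $u$ be an $\h$-valued control, and let $p$ and $q$ be step processes. Extend the probability space by independent symmetric signs $\zeta_k$ that are independent of $\cF_1$. Put $\cG_k=\cF_{t_k}\vee\sigma(\zeta_0,\dots,\zeta_{k-1})$, and then enlarge the filtration by revealing $\zeta_k$ at time $t_k$. Let $h_t=p_{t_k}v$ on the first half of $J_k$, and $h_t=q_{t_k}w$ on the second half. Set $u^n_t=A\zeta_kh_t$ on $J_k$, where now $A=\kappa^{-1/2}$. Again $A\sqrt\Delta\to0$.

Fix $k$, and let $Z^{\pm}$ be the solutions obtained by replacing $\zeta_k$ with $\pm1$. They agree with $Z$ up to time $t_k$ and do not depend on $\zeta_k$. Hence
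\begin{equation}
\bar f_t=\frac A2\,\E\big[h_t(Z^+_t)-h_t(Z^-_t)\,\big|\,\cG_k\big],\quad t\in J_k.
\label{E:anti}
\end{equation}
On $J_k$, the difference $Y=Z^+-Z^-$ satisfies
\begin{align*}
Y_t&=A\int_{t_k}^tK(t-s)\big[h_s(Z^+_s)+h_s(Z^-_s)\big]ds\\
&\quad+\int_{t_k}^tK(t-s)\big[(b+u_s)(Z^+_s)-(b+u_s)(Z^-_s)\big]ds\\
&\quad+\iota\int_{t_k}^tK(t-s)\big[\sigma(Z^+_s)-\sigma(Z^-_s)\big]dW_s.
\end{align*}
The first term is bounded by $CA\kappa$. Given $\cG_k$, the conditional $L^2$-norm of the other two is at most $C\eta$ times the supremum over $s\in J_k$ of that of $Y_s$. For large $n$, we conclude that $\E[|Y_t|^2|\cG_k]\le C(A\kappa)^2$. Since $A^2\kappa=1$, formula (\ref{E:anti}) gives $|\bar f_t|\le C$. So (\ref{E:a}) and (\ref{E:mod}) hold.

The quantity $\E|Z_s-Z_{t_k}|^2$ is the mean of the corresponding quantities for $Z^+$ and $Z^-$. Therefore $\E|Z^\pm_s-Z_{t_k}|^2\le C\eta^2$ on $J_k$, and
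$$
Y_t=2A\int_{t_k}^tK(t-s)h_s(Z_{t_k})\,ds+O(A\kappa\eta)\quad\mbox{in }L^2(\PP).
$$
We substitute this in (\ref{E:anti}) and use the mean value theorem and the Cauchy--Schwarz inequality. The result is
$$
\bar f_t=\frac1\kappa\int_{t_k}^tK(t-s)\,(\nabla_{h_s}h_t)(Z_{t_k})\,ds+O(\eta)\quad\mbox{in }L^1(\PP).
$$
By (\ref{E:g1}) and (\ref{E:g2}), condition (\ref{E:b}) holds with
$$
g=\gamma_1\big(p^2\nabla_vv+q^2\nabla_ww\big)+\gamma_2\,pq\,\nabla_vw.
$$
As in the previous proof, $X^{\iota,u+g}\in\Gamma$ almost surely.

Suppose that $\nabla_vv\in\h$, and let $c$ be a step process. Take $p=1/\varepsilon$ and $q=\varepsilon c/\gamma_2$, and replace $u$ with the $\h$-valued control $u-\gamma_1p^2\nabla_vv$. Then the solution with the control
$$
u+c\nabla_vw+\varepsilon^2\gamma_1\gamma_2^{-2}c^2\,\nabla_ww
$$
lies in $\Gamma$ almost surely. It remains to let $\varepsilon\to0$ and use Lemma \ref{L:stab}. If $\nabla_ww\in\h$, interchange the choices of $p$ and $q$.
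\end{proof}

\begin{corollary}\label{C:adm}
Every space $\g_n$ is both $(0,\cC_2)$-admissible and $(1,\cS)$-admissible.
\end{corollary}

\begin{proof}
The space $\g_2$ is $(0,\cC_2)$-admissible by definition. If $u$ is a $\g_1$-valued control, then the law of $X^{1,u}$ is equivalent to that of $X$, by Girsanov's theorem and strong uniqueness. So $\g_1$ is $(1,\cS)$-admissible. By repeated use of Lemma \ref{L:noise}, so is $\g_2$.

Suppose that $\g_n$ is admissible, in either sense, for some $n\ge2$. Let $v$ and $w$ be monomials with $\deg v+\deg w=n+1$. If the two degrees differ, then the smaller one is at most $n/2$. Hence $\nabla_vv\in\g_n$ or $\nabla_ww\in\g_n$. By Lemma \ref{L:signs}, we can adjoin all such products $\nabla_vw$ to $\g_n$, one at a time, and keep admissibility.

If the degrees are equal, then both are at least two, and $w=\nabla_{w'}w''$ for some monomials $w'$ and $w''$. Each term on the right-hand side of (\ref{E:prelie}) is a product of two monomials, one of which is $w'$ or $w''$. The degree of that factor is less than $(n+1)/2$, so these terms have already been adjoined. Thus $\g_{n+1}$ is admissible.
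\end{proof}

\subsection{A Family of Anisotropic Norms}\label{SS:norm}
Let $\Lambda\ge1$ be a parameter. For $0<\delta\le1$, put
$$
r(\delta)=\delta^{H/3},\qquad\omega(\delta)=\Lambda\omega_0(\delta),\qquad\mu(\delta)=\min\{r(\delta)^{-1},\omega(\delta)^{-1}\}.
$$
If $H>0$, let $N$ be the integer determined by $\frac{NH}3\le\frac12+\frac{2H}3<\frac{(N+1)H}3$. If $H=0$, take $N$ from Assumption F. Every $\xi\in\R^d$ can be written as
\begin{equation}
\xi=U_\delta(x)(a,z):=\sum_{\deg v\le N}a_v\,r(\delta)^{\deg v}\,v(x)+\omega(\delta)z,
\label{E:rep}
\end{equation}
where $v$ runs over monomials, $a_v\in\R$, and $z\in\R^d$. Let $|\xi|_{x,\delta}$ be the least Euclidean norm of $(a,z)$ in such a representation. With $Q_\delta=U_\delta U_\delta^{T}$, the minimizer is $U_\delta^TQ_\delta^{-1}\xi$, and
$$
|\xi|_{x,\delta}=|Q_\delta(x)^{-1/2}\xi|.
$$
Denote by $P_\delta(x)\xi$ the sum over $v$ in (\ref{E:rep}) for the minimizer. For fixed $\delta$ and $\Lambda$, the matrix $P_\delta=I-\omega(\delta)^2Q_\delta^{-1}$ is bounded and Lipschitz in $x$.

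The constants in the next lemma do not depend on $\Lambda$ or $\delta$.

\begin{lemma}\label{L:norm}
(i) We have
$$
|\xi|_{x,\delta}\le\frac{|\xi|}{\omega(\delta)},\qquad|\sigma_j(x)|_{x,\delta}\le C\mu(\delta),\qquad|\xi-P_\delta(x)\xi|\le\omega(\delta)|\xi|_{x,\delta}.
$$
The coefficients of the vectors $v(x)$ in $P_\delta(x)\xi$ are bounded by $|\xi|_{x,\delta}$.

(ii) If $\delta\le\delta'\le1$, then $|\xi|_{x,\delta}\le C(\delta'/\delta)^{5/6}|\xi|_{x,\delta'}$.

(iii) There is $c_0>0$ with the following property. If $x,x'\in B_R$ and $|x'-x|_{x,\delta}\le c_0$, then $\frac12|\xi|_{x,\delta}\le|\xi|_{x',\delta}\le2|\xi|_{x,\delta}$ for all $\xi$.
\end{lemma}

\begin{proof}
Part (i) is immediate from (\ref{E:rep}). For (ii), note that each weight in (\ref{E:rep}) grows by a factor of at most $C(\delta'/\delta)^{5/6}$ when $\delta$ is replaced by $\delta'$. If $H>0$, the weights are powers with exponents at most $\frac12+\frac{2H}3\le\frac56$. If $H=0$, then $r=1$, and $\omega_0=\kappa$ is regularly varying with index $\frac12$.

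To prove (iii), we drop $\delta$ from the notation. Let $x\in B_R$, and let $(a,z)$ be the minimizer for a vector $\zeta$ at $x$. The derivative of a column $r^{\deg w}w$ of $U$ in the direction $\zeta$ is
$$
\sum_va_v\,r^{\deg v+\deg w}\,\nabla_vw(x)+\omega\,r^{\deg w}Dw(x)z.
$$
We claim that its $|\cdot|_x$-norm is at most $C|\zeta|_x$. For the last term, this follows from (i). If $\deg v+\deg w\le N$, then $r^{\deg v+\deg w}\nabla_vw$ is itself a column of $U$. For the remaining terms, use Assumption F if $H=0$. If $H>0$, use (i) and the inequality $r^{N+1}\le\omega$.

Thus $\partial_\zeta U=U\Xi$ for a matrix $\Xi$ of norm at most $C|\zeta|_x$. The vector $p=U^TQ^{-1}\xi$ has length $|\xi|_x$, and $\partial_\zeta|\xi|_x^2=-2\langle\Xi p,p\rangle$. Hence, for $\xi\ne0$,
\begin{equation}
\big|\partial_\zeta\log|\xi|_x\big|\le C_1|\zeta|_x,\quad x\in B_R.
\label{E:self}
\end{equation}
Take $c_0=1/(3C_1)$ and $\zeta=x'-x$. By (\ref{E:self}), the function $\phi(s)=|\zeta|_{x+s\zeta}$ satisfies $|\phi'|\le C_1\phi^2$. Since $\phi(0)\le c_0$, we have $\phi\le2c_0$ on $[0,1]$. A second application of (\ref{E:self}) shows that $\log|\xi|_{x+s\zeta}$ varies by at most $\frac23<\log2$.
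\end{proof}

\subsection{Switching the Noise On and Off}\label{SS:switch}
For $\iota=0$, the next lemma says that a control can imitate the noise. For $\iota=1$, it says that a control can cancel the noise.

\begin{lemma}\label{L:switch}
Let $\iota\in\{0,1\}$, let $u$ be a control, and let $0<\varepsilon<1$. There is a $\g_N$-valued control $\tilde u$ such that
$$
\PP\big(\|X^{1-\iota,u}\|<R-1,\ \|X^{\iota,u+\tilde u}-X^{1-\iota,u}\|>\varepsilon\big)\le\varepsilon.
$$
\end{lemma}

\begin{proof}
We use three parameters, $y\ge2$, $\Lambda\ge1$, and $\Delta=2^{-n}\le\frac12$, which will be chosen in this order. The constants denoted by $C$ do not depend on them.

\smallskip
\emph{Step 1. The scheme.} Define $Z$ by
\begin{align*}
Z_t=x_0&+\int_0^tK(t-s)\big[(b+u_s)(Z_s)\,ds+\iota\,dM_s\big]\\
&+(1-2\iota)\int_0^tK(t-s)P_\Delta(Z_s)F_s\,ds.
\end{align*}
Here $M_t=\int_0^t\sigma(Z_s)\,dW_s$, $F=0$ on $J_0$, and $F=(M_{t_k}-M_{t_{k-1}})/\Delta$ on $J_k$ for $k\ge1$. The value of $F$ on a cell is known at its left endpoint, so the equation can be solved cell by cell.

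For $\tau\in J_{k-1}$, put $K_\Delta(t,\tau)=\Delta^{-1}\int_{J_k}K(t-s)\,ds$. This kernel is bounded and vanishes for $\tau\ge t$. Set
\begin{align*}
L(t,\tau)&=\iota K(t-\tau)+(1-2\iota)K_\Delta(t,\tau),\\
G_s&=(1-2\iota)\big(P_\Delta(Z_s)F_s-F_s\big).
\end{align*}
Then the scheme takes the form
\begin{equation}
Z_t=x_0+\int_0^tK(t-s)\big[(b+u_s)(Z_s)+G_s\big]ds+\int_0^tL(t,\tau)\sigma(Z_\tau)\,dW_\tau.
\label{E:Z}
\end{equation}
Jensen's inequality and Lemma \ref{L:ker}(ii) give
\begin{equation}
\begin{split}
\|L(t,\cdot)-L(t',\cdot)\|_{L^2}&\le C\eta(|t-t'|),\\
\|L(t,\cdot)-(1-\iota)K(t-\cdot)\|_{L^2}&\le C\eta(\Delta).
\end{split}
\label{E:L}
\end{equation}
Our task is to show that $G$ is small.

\smallskip
\emph{Step 2. The stopping time.} Let $\mathcal D$ be the family of closed dyadic intervals $[s,s+\delta]\subset[0,1]$ with $\delta\ge\Delta$. Let $\vartheta$ be the first time $t$ at which either $|Z_t|\ge R$, or
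$$
|Z_t-Z_s|_{Z_s,\delta}\ge c_0\quad\mbox{for some }[s,s+\delta]\in\mathcal D\mbox{ containing }t.
$$
Put $\vartheta=1$ if there is no such time. Applying Lemma \ref{L:norm}(iii) at most twice, we see that for $[s,s+\delta]\in\mathcal D$,
\begin{equation}
\tfrac14|\xi|_{Z_s,\delta}\le|\xi|_{Z_\tau,\delta}\le4|\xi|_{Z_s,\delta}\quad\mbox{if }s\le\tau\le(s+2\delta)\wedge\vartheta.
\label{E:cmp}
\end{equation}

\smallskip
\emph{Step 3. Martingale estimates.} Fix $I=[s,s+\delta]\in\mathcal D$. For $i\ge0$, put
$$
\delta_i=\min\{2^{i+2}\delta,1\},\qquad s_i=(\lfloor s/\delta_i\rfloor-1)^+\,\delta_i,
$$
and stop at the first $i$ for which $s_i=0$. The intervals $I_0=[s_0,s+\delta]$ and $I_i=[s_i,s_{i-1}]$, $i\ge1$, partition $[0,s+\delta]$. Moreover, $[s_i,s_i+\delta_i]\in\mathcal D$ and $s+\delta\le s_i+2\delta_i$. For $t\in I$, define
$$
V^{I,i}_t=\int_{I_i}\big(L(t,\tau)-L(s,\tau)\big)\mathbf 1_{\{\tau\le\vartheta\}}\,Q_{\delta_i}(Z_{s_i})^{-1/2}\sigma(Z_\tau)\,dW_\tau.
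$$
The matrix $Q_{\delta_i}$ is frozen at the left endpoint of $I_i$, so this is an It\^o integral. By (\ref{E:cmp}) and Lemma \ref{L:norm}(i), the random factor in the integrand is bounded by $C\mu(\delta_i)$.

For $i=0$, (G1) and (\ref{E:L}) yield
$$
\|V^{I,0}_t-V^{I,0}_{t'}\|_*\le C\mu(\delta_0)\eta(|t-t'|).
$$
For $i\ge1$, we have $s-s_{i-1}\ge\delta_i/2\ge4\Delta$. So for $t\in I$ and $\tau\in I_i$, the expression $L(t,\tau)$ involves only values of $K$ on $[\delta_i/4,2\delta_i]$. By Lemma \ref{L:ker}(i), $|\partial_tL(t,\tau)|\le C\eta(\delta_i)\delta_i^{-3/2}$. Therefore,
$$
\|V^{I,i}_t-V^{I,i}_{t'}\|_*\le C2^{-i}\mu(\delta_i)\eta(\delta_i)\,|t-t'|/\delta.
$$
Note that $V^{I,i}_s=0$, that $\lambda(\delta)\le C\sqrt{1+i}\,\lambda(\delta_i)$, and that $\eta\lambda\le\psi$. In both cases, (G2) shows that
\begin{equation}
\sup_{t\in I}|V^{I,i}_t|\le Cy\,2^{-i}\sqrt{1+i}\;\psi(\delta_i)\mu(\delta_i)
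\label{E:V}
\end{equation}
outside an event of probability at most $2\exp\{-y^2\lambda(\delta)^2\}$. Similarly, for each $k\ge1$, (G1) gives
\begin{equation}
|M_{t_k\wedge\vartheta}-M_{t_{k-1}\wedge\vartheta}|_{Z_{t_{k-1}},\Delta}\le Cy\lambda(\Delta)\sqrt\Delta/r(\Delta)
\label{E:M}
\end{equation}
outside an event of probability at most $2\exp\{-y^2\lambda(\Delta)^2\}$.

Let $\Omega_0$ be the event on which all the inequalities (\ref{E:V}) and (\ref{E:M}) hold. There are $2^j$ dyadic intervals of length $2^{-j}$, and each has at most $j+1$ indices $i$. Hence
$$
\PP(\Omega_0^c)\le2\sum_{j\ge0}2^j(j+2)\exp\{-y^2(1+j\log2)\}\le Ce^{-y^2}.
$$
We fix $y$ so that $\PP(\Omega_0^c)\le\varepsilon/2$.

\smallskip
\emph{Step 4. Closing the estimate.} We argue on $\Omega_0$, for $t\le\vartheta$. By (\ref{E:M}) and (\ref{E:cmp}),
\begin{equation}
|F_t|_{Z_t,\Delta}\le\Theta:=\frac{Cy\lambda(\Delta)}{\sqrt\Delta\,r(\Delta)}.
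\label{E:F}
\end{equation}
Lemma \ref{L:norm}(i) then gives $|G_t|\le\omega(\Delta)\Theta$. For fixed $\Lambda$, this bound tends to zero with $\Delta$, by the last limit in Lemma \ref{L:ker}(iii). We only consider $\Delta$ so small, depending on $\Lambda$, that $\omega(\Delta)\Theta\le1$.

Let $t\in I=[s,s+\delta]\in\mathcal D$. By Lemma \ref{L:ker}(ii), the Lebesgue integral in (\ref{E:Z}) contributes to $Z_t-Z_s$ a vector of length at most $C\omega_0(\delta)$. Its $|\cdot|_{Z_s,\delta}$-norm is at most $C/\Lambda$. The stochastic integral contributes $\sum_iQ_{\delta_i}(Z_{s_i})^{1/2}V^{I,i}_t$. The $i$-th term of this sum has $|\cdot|_{Z_{s_i},\delta_i}$-norm equal to $|V^{I,i}_t|$. We move the base point to $Z_s$ by (\ref{E:cmp}), and then change the scale to $\delta$ by Lemma \ref{L:norm}(ii). With (\ref{E:V}), this gives
\begin{align*}
|Z_t-Z_s|_{Z_s,\delta}&\le\frac C\Lambda+Cy\sum_i2^{-i/6}\sqrt{1+i}\;\psi(\delta_i)\mu(\delta_i)\\
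&\le\frac C\Lambda+Cy\sup_{0<\delta'\le1}\psi(\delta')\mu(\delta').
\end{align*}
The supremum tends to zero as $\Lambda\to\infty$. Indeed, $\psi\mu\le\psi/r$ is small near zero by Lemma \ref{L:ker}(iii), while $\psi\mu\le\psi(1)/(\Lambda\omega_0)$ away from zero. We fix $\Lambda$ so that the right-hand side above is at most $c_0/2$. It follows that, on $\Omega_0$,
\begin{equation}
\vartheta=1\quad\mbox{or}\quad|Z_\vartheta|=R.
\label{E:alt}
\end{equation}

\smallskip
\emph{Step 5. Convergence.} Let $\vartheta'=\vartheta\wedge\inf\{t:|F_t|_{Z_t,\Delta}>\Theta\}$. By (\ref{E:F}), $\vartheta'=\vartheta$ on $\Omega_0$. For $t<\vartheta'$, the vector $(1-2\iota)P_\Delta(Z_t)F_t$ is a combination of the vectors $v(Z_t)$, $\deg v\le N$, with coefficients bounded by $\Theta$. Let $\tilde u_t$ be the same combination of the fields $v$, and put $\tilde u_t=0$ for $t\ge\vartheta'$. Then $\tilde u$ is a $\g_N$-valued control, and $X^{\iota,u+\tilde u}=Z$ on $[0,\vartheta']$.

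Let $\widetilde Z$ solve (\ref{E:Z}) with $G$ replaced by the given process $G\mathbf 1_{[0,\vartheta')}$. By uniqueness, $\widetilde Z=Z$ on $[0,\vartheta']$. The process $\widetilde Z$ satisfies the equation for $X^{1-\iota,u}$ with the extra term
$$
\big(K*G\mathbf 1_{[0,\vartheta')}\big)(t)+\int_0^t\big(L(t,\tau)-(1-\iota)K(t-\tau)\big)\sigma(\widetilde Z_\tau)\,dW_\tau.
$$
Since $|G|\le\omega(\Delta)\Theta$ before $\vartheta'$, and (\ref{E:L}) holds, Lemma \ref{L:stab} applies as $\Delta\to0$. We fix $\Delta$ so that $\PP(\|\widetilde Z-X^{1-\iota,u}\|>\varepsilon)\le\varepsilon/2$.

Suppose that $\Omega_0$ occurs, that $\|\widetilde Z-X^{1-\iota,u}\|\le\varepsilon$, and that $\|X^{1-\iota,u}\|<R-1$. Then $|Z_\vartheta|=|\widetilde Z_\vartheta|<R$. By (\ref{E:alt}), $\vartheta'=\vartheta=1$, and so $X^{\iota,u+\tilde u}=\widetilde Z$ on $[0,1]$. The lemma follows.
\end{proof}

\subsection{End of the Proof of Theorem \ref{T:main}}\label{SS:end}
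Applying Corollary \ref{C:adm} with $\iota=0$ to deterministic controls, we get $\cC_n=\cC_2$ for $n\ge2$. Let $\|\varphi\|<R-2$ and $0<\varepsilon<1$.

Suppose that $\varphi\in\cS$. The event $\{\|X-\varphi\|<\varepsilon\}$ has positive probability, and $\|X\|<R-1$ on it. Apply Lemma \ref{L:switch} with $\iota=0$, $u=0$, and a tolerance smaller than both $\varepsilon$ and this probability. We obtain a control $\tilde u$ such that $\|X^{0,\tilde u}-\varphi\|<2\varepsilon$ with positive probability. By Corollary \ref{C:adm}, $X^{0,\tilde u}\in\cC_2$ almost surely. Since $\varepsilon$ is arbitrary, $\varphi\in\cC_2$.

Conversely, suppose that $\varphi\in\cC_2$. Choose a deterministic $\g_2$-valued control $u$ with $\|X^{0,u}-\varphi\|<\varepsilon$. Lemma \ref{L:switch} with $\iota=1$ provides a control $\tilde u$ such that $\|X^{1,u+\tilde u}-\varphi\|<2\varepsilon$ with positive probability. By Corollary \ref{C:adm}, $X^{1,u+\tilde u}\in\cS$ almost surely. Since $\cS$ is closed, $\varphi\in\cS$.

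In view of the reduction in Subsection \ref{SS:loc}, Theorem \ref{T:main} is proved. \qed

\end{document}
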